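\documentclass[12pt]{amsart}
\usepackage[a4paper,hscale=0.74,vscale=0.78,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\Bt}{\tilde B}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\dd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Explicit contraction rates for hypoelliptic Navier--Stokes]{Explicit contraction rates for the two-dimensional Navier--Stokes equations with hypoelliptic noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the two-dimensional torus we study the vorticity equation
\[
dX_t=\nu\Delta X_t\,dt-B(X_t,X_t)\,dt+f\,dt+dW_t,
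\]
where $f$ and the Wiener process $W$ act on a fixed finite set of Fourier modes satisfying the condition of Hairer and Mattingly. Four modes suffice. We prove that, as $\nu\to0$, the Markov kernels contract in a Kantorovich distance at a rate of at least $\exp(-C\,\Rey\,(\log\Rey)^4)$, where $\Rey=\nu^{-3/2}$ is the Reynolds number produced by the noise. The mixing time is thus at most exponential in the Reynolds number, up to logarithms. The proof combines a lower bound on the probability that the flow becomes laminar with a coupling that controls more and more modes as two solutions approach each other.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\HH,\ip\cdot\cdot,|\cdot|)$ be the space of real square-integrable functions with mean zero on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Write $\KK x$ for the divergence-free, mean-zero velocity field with vorticity $x$, and put $B(x,y)=\KK x\cdot\nabla y$. Fix a finite set $\ZZ=-\ZZ\subset\mathbb Z^2\setminus\{0\}$. Let $q_1,\dots,q_d$ be positive multiples of the functions $\cos(k\cdot\xi)$ and $\sin(k\cdot\xi)$, with one $k$ taken from each pair $\pm k\in\ZZ$, and let $\HH^l$ be their span. For independent standard Brownian motions $W^j$, set $W_t=\sum_jW^j_tq_j$. The Navier--Stokes equations with viscosity $\nu$ read
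\begin{equation}\label{eq:main}
dX_t=\bigl(\nu\Delta X_t-B(X_t,X_t)+f\bigr)\,dt+dW_t,\qquad X_0=x\in\HH .
\end{equation}
The equation can be solved pathwise and defines Feller kernels $(p_t)$ on $\HH$, see \cite{KS}. Throughout we work under the hypotheses of Hairer and Mattingly \cite{HM06,HM08}.

\begin{assumption}\label{ass:Z}
The set $\ZZ$ generates the group $\mathbb Z^2$ and contains two vectors of different length.
\end{assumption}

\begin{assumption}
The deterministic force $f$ belongs to $\HH^l$.
\end{assumption}

Under these assumptions there is, for every $\nu>0$, a unique invariant probability measure $\pi$ \cite{HM06}, and the kernels have a spectral gap in a Wasserstein distance \cite{HM08}. The point of these theorems is that the noise does not depend on $\nu$, so they cover the turbulent regime $\nu\to0$. They do not say how long it takes to reach equilibrium in that regime. We prove that this time is at most
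\[
\exp\bigl(C\,\Rey\,(\log\Rey)^4\bigr),\qquad \Rey=\nu^{-3/2}.
\]
As far as we know, no explicit bound in terms of $\nu$ was available for \eqref{eq:main} with a fixed finite number of forced modes.

\medskip
\textbf{Outline.} Section \ref{sec:results} contains the statements, of which Theorem \ref{thm:main} is the central one. Section \ref{sec:couplings} describes the couplings and Section \ref{sec:proofs} contains the proofs. In Section \ref{sec:appl} we deduce the bound on the mixing time and say what remains open. We first discuss earlier work.

\medskip
Eberle \cite{Eberle} obtains explicit rates for elliptic diffusions by fitting a concave distance to a coupling; Lyapunov weights are added in \cite{EGZ}. Zimmer \cite{Zimmer} carries this over to degenerate equations in Hilbert space with Lipschitz drift, provided that the noise acts directly on every direction in which the drift fails to contract. That article is our starting point. The early mixing results for \eqref{eq:main} need the same kind of hypothesis \cite{EMS,BKL,KS}. In \cite{BKL}, for instance, the number of forced modes grows like $\nu^{-3}$.

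Under Assumption \ref{ass:Z} the noise reaches most directions only through Lie brackets. The theory for this case \cite{MP,HM06,HM08,HM11} applies a non-adapted Norris lemma once per bracket and loses a power of the small parameter each time. Its constants are not explicit. Later results, such as \cite{KNS} for bounded noise and \cite{LXZ} for localized white noise, also concern a fixed viscosity. Bedrossian and Liss \cite{BL} obtain sharp rates for Galerkin truncations with small noise, with constants that depend on the truncation.

Our proof has three ingredients. The first is a lower bound of order $\exp(-C\,\Rey\,(\log\Rey)^4)$ on the probability that the flow becomes laminar and stays so. It rests on an antithetic comparison of two solutions and on a symmetrization of Brownian paths, the latter in the spirit of \cite{Sussmann}. This is the main new estimate and it determines the exponent.

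The second is a coupling that corrects all frequencies up to $N$ at a cost exponential in $N^2$. The regularized control comes from \cite{HM06}, and its use as a transformation of the noise from \cite{Shirikyan,KNS}. We bound the cost by a single stochastic Taylor expansion of high order, an idea going back to Kusuoka and Stroock \cite{KuSt}. The closest work here is by Lin, Liu and Lu \cite{LLL}, who treat the primitive equations by a Brownian-signature argument whose bracket depth grows with the resolution. We do not claim this mechanism as new. We give a full proof because we need the dependence on viscosity and time.

The third is to alternate control and dissipation at increasing frequencies, as Lebeau and Robbiano \cite{LR} do for the heat equation. As a result, the large cost of hypoellipticity enters the final exponent only through logarithms. The ingredients are assembled along the lines of the weak Harris theorem \cite{HMS}, with a small H\"older exponent as in \cite{BKS}.

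\section{Main Results}

\subsection{Results}\label{sec:results}

The letter $C$ denotes constants that depend only on $q_1,\dots,q_d$ and $f$. All statements are made for $0<\nu\le\nu_0$, where $\nu_0$ is small and depends on the same data. We put
\[
L=\log(1/\nu),\qquad \Rey=\nu^{-3/2},\qquad h=\sqrt\nu/L,\qquad \sigma^2=\textstyle\sum_j|q_j|^2 .
\]
Let $|x|_s=|(-\Delta)^{s/2}x|$, with inner product $\ip\cdot\cdot_s$, so that $|x|_{-1}$ is the $L^2$ norm of the velocity. The orthogonal projections onto $\HH^l$ and onto the frequencies $|k|\le N$ are $P^l$ and $P_N$.

The first statement says that the flow becomes small with a probability that is only exponentially small in $\Rey\,L^4$.

\begin{proposition}\label{prop:quench}
For $|x|\le\nu^{-2}$ and $T_1\in[4L/\nu,5L/\nu]$,
\[
P_x\bigl[\,|X_{T_1}|^2\le h\,\bigr]\ \ge\ \exp(-C\,\Rey\,L^4).
\]
\end{proposition}

The second concerns two solutions that are already very close.

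\begin{theorem}\label{thm:local}
There is a constant $C_*\ge1$ with the following property. Let $0<\tau\le\nu^{20}$, let $1\le N\le1/\tau$ be an integer, and put $\delta_N=\tau^{C_*N^2}$. If $|x|\le\nu^{-2}$ and $r=|x-y|\le\delta_N$, then there is a coupling $(W,W')$ of two copies of the noise on $[0,\tau]$ such that the corresponding solutions $X,Y$ started at $x,y$ satisfy:
\begin{itemize}
\item[(a)] with probability at least $1-\tau^2$,
\[
|X_\tau-Y_\tau|\le C_*r\qquad\text{and}\qquad|X_\tau-Y_\tau|_{-1}\le C_*r/N;
\]
\item[(b)] with probability at least $1-\tau^2r/\delta_N$, either $W'=W$ or $|X_\tau-Y_\tau|\le C_*r$.
\end{itemize}
\end{theorem}

For a continuous cost $\dd\ge0$, let $\WW_\dd(\mu,\mu')$ be the infimum of $E[\dd(X,Y)]$ over all couplings $(X,Y)$ of $\mu$ and $\mu'$. For the cost $|x-y|$ we write $\WW^1$. We can now state the main theorem.

\begin{theorem}\label{thm:main}
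There are a semimetric $\dd$ on $\HH$ and a rate
\[
c\ \ge\ \exp(-C\,\Rey\,L^4)
\]
such that for all probability measures $\mu,\mu'$ on $\HH$ and all $t\ge0$,
\[
\WW_\dd(\mu p_t,\mu'p_t)\ \le\ 2\,e^{-ct}\,\WW_\dd(\mu,\mu').
\]
The semimetric is
\[
\dd(x,y)=g(|x-y|)\,\bigl(1+\epsilon V(x)+\epsilon V(y)\bigr),
\]
where $g(r)=\min\{1,r/\delta\}^\theta$ and $V(x)=\exp(\eta_0\nu|x|^2)$. Here $\eta_0>0$ does not depend on $\nu$, $\theta=\nu^7$, $\exp(-\nu^{-C})\le\delta\le1$ and $\exp(-C\,\Rey\,L^4)\le\epsilon\le1$.
\end{theorem}

The parameters are specified in \eqref{eq:delta} and \eqref{eq:rate}. The next two statements do not involve $\delta$ or $\theta$.

\begin{corollary}\label{cor:W1}
For every probability measure $\mu$ and every $t\ge0$,
\[
\WW^1(\mu p_t,\pi)\le\exp(C\,\Rey\,L^4)\,e^{-ct}\int V\,d\mu .
\]
\end{corollary}

\begin{corollary}\label{cor:avg}
If $\varphi:\HH\to[-1,1]$ is $1$-Lipschitz, then for all $x\in\HH$ and $t>0$,
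\[
E_x\Bigl[\Bigl(\frac1t\int_0^t\varphi(X_s)\,ds-\int\varphi\,d\pi\Bigr)^2\Bigr]\le\frac{16\,(3+\epsilon V(x))}{c\,t}.
\]
\end{corollary}

\subsection{Couplings}\label{sec:couplings}

\subsubsection{Synchronous coupling}
Put $\Bt(x,y)=B(x,y)+B(y,x)$. While $X$ and $Y$ are driven by the same noise, $\rho=Y-X$ solves
\begin{equation}\label{eq:diff}
\dot\rho=\nu\Delta\rho-\Bt(X,\rho)-B(\rho,\rho).
\end{equation}
With $u=\KK x$ and $v=\KK y$ we have
\begin{equation}\label{eq:forms}
\Bt(x,y)=\operatorname{div}(uy+vx)=\operatorname{curl}\operatorname{div}(u\otimes v+v\otimes u),
\end{equation}
as well as $\ip{\Bt(x,y)}y=\int(v\cdot\nabla x)\,y$ and $\ip{\Bt(x,y)}y_{-1}=\int(v\cdot\nabla u)\cdot v$. For $s\in\{-1,0\}$ it follows that $\ip{B(y,y)}y_s=0$ and, by the Sobolev inequalities,
\begin{equation}\label{eq:B}
|\Bt(x,y)|_{s-1}\le C|x||y|_{s+1},\qquad
|\ip{\Bt(x,y)}y_s|\le C|x||y|_s^{1/2}|y|_{s+1}^{3/2}.
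\end{equation}
Also $|\ip{\Bt(x,y)}y|\le C|x|_1|y||y|_1$, which gives
\begin{equation}\label{eq:growth}
|\rho_t|\le|\rho_0|\exp\Bigl(\frac C\nu\int_0^t|X_u|_1^2\,du\Bigr).
\end{equation}
By \eqref{eq:B}, $\frac d{dt}|\rho|_s^2\le-\nu|\rho|_{s+1}^2+C\nu^{-3}|X|^4|\rho|_s^2$. Suppose that $|X|\le C\nu^{-2}$ on $[0,\tau]$ with $\tau\le\nu^{20}$. The case $s=-1$ gives $\nu\int_0^\tau|\rho|^2\le C|\rho_0|_{-1}^2$, and the case $s=0$ gives $|\rho_\tau|\le C|\rho_t|$ for $t\le\tau$. Hence
\begin{equation}\label{eq:smooth}
|\rho_\tau|\le C(\nu\tau)^{-1/2}|\rho_0|_{-1}.
\end{equation}

\subsubsection{Shift coupling}\label{sec:shift}
We identify a path $w=(w^1,\dots,w^d)$ with $\sum_jw^jq_j$ and put $\|w\|=\max_j\sup_t|w^j_t|$. Let $\Phi(x,w)$ be the solution at time $\tau$ with initial value $x$ and noise path $w$. Let $\mathcal H_M$ be the space of paths that start at $0$ and are linear on each of $M$ equal subintervals of $[0,\tau]$, with the Cameron--Martin norm. Put
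\[
J=D_x\Phi(x,w),\qquad A=D_w\Phi(x,w)|_{\mathcal H_M}.
\]
For $b>0$ and $\chi(u)=\min\{1,(2-u)^+\}$, define
\begin{equation}\label{eq:shift}
\Psi(w)=w+v(w),\qquad v(w)=-\chi(\|w\|)\,A^*(AA^*+b^2)^{-1}J(y-x).
\end{equation}
A \emph{shift coupling} is a pair $(W,W')$ of copies of the noise for which $P[W'\ne\Psi(W)]$ equals the total variation distance between the laws of $\Psi(W)$ and $W$. It is obtained from the usual maximal coupling, measurably in $(x,y)$. The shift is not adapted.

\subsubsection{Switching between shift and synchronous coupling}
We describe the strategy here; the precise construction is in the proof of Lemma \ref{lem:global}. The two solutions first run independently until Proposition \ref{prop:quench} has made both small. From then on we ask that the noise of $X$ be \emph{quiet}, meaning that a few of its iterated integrals almost vanish on each window of length $h$. This costs a factor $h^C$ in probability per window. Under a quiet noise, synchronous coupling contracts at a rate of order $\nu$.

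Reaching the distance $\delta$ at this rate would take too long. But at distance $2^{-k}$, Theorem \ref{thm:local} applies with $N^2\approx k/L$. One shift step then moves the difference to frequencies above $N$, where viscosity halves it in time $CL/(\nu k)$. These times form a harmonic series, so the distance $\delta$ is reached in time $CL^2/\nu$. The number of windows is $C\,\Rey\,L^3$.

\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:quench}]
Put $\ell=\sqrt\nu/L^2$, $\beta=L/\ell$ and $T_0=2L/\nu$. We add to the noise the adapted drift $u=-f$ on $[0,T_0]$ and $u=-f-\beta P^lX$ on $[T_0,T_1]$. In this proof $X$ denotes the controlled process. It\^o's formula gives $E|X_{T_0}|^2\le C/\nu$. Measuring time from $T_0$, we have
\begin{equation}\label{eq:feedback}
dX=(\mathsf AX-B(X,X))\,dt+dW,\qquad\mathsf A=\nu\Delta-\beta P^l .
\end{equation}
The functions $e(t)=E|X_t|^2$ and $D(t)=E|X_t|_1^2\ge e(t)$ satisfy
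\begin{equation}\label{eq:balance}
\dot e=-2\nu D+\sigma^2-2\beta E|P^lX_t|^2 .
\end{equation}
The next lemma shows that the feedback removes almost all the enstrophy injected by the noise.

\begin{lemma}\label{lem:variance}
The solution of \eqref{eq:feedback} with $X_0=x\in\HH$ satisfies
\[
\sigma^2-2\beta E|P^lX_\ell|^2\le C\nu\ell+CL^3\ell\,E\int_0^\ell|X_s|_1^2\,ds+CL\ell^2|x|^2 .
\]
\end{lemma}

Since $L^3\ell^2=\nu/L$, the lemma and the Markov property give, for $t\ge\ell$,
\[
\dot e(t)\le-2\nu D(t)+C\nu\ell+\frac{C\nu}L\Bigl(\frac1\ell\int_{t-\ell}^tD(s)\,ds+D(t-\ell)\Bigr).
\]
For $t\le\ell$ we use $\dot e\le-2\nu D+\sigma^2$. Multiply by $e^{\nu t}$ and integrate. As $L$ is large, the delayed terms are absorbed, and we get $e(t)\le Ce^{-\nu t}/\nu+C\ell$. At the final time $t=T_1-T_0\ge2L/\nu$ this is at most $C\ell=Ch/L$. So the controlled process ends in $\{|x|^2\le h\}$ with probability at least $1/2$.

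Let $Q$ be the law of $W+\int u\,dt$ and $P$ that of $W$. By Girsanov's theorem the relative entropy satisfies $H(Q|P)\le CE\int|u|^2dt$. Integrating \eqref{eq:balance} gives $2\beta\int E|P^lX|^2dt\le C/\nu+\sigma^2T_1$. Therefore $H(Q|P)\le C\beta L/\nu=C\,\Rey\,L^4$. The claim follows from the inequality $Q(\mathcal E)\log(1/P(\mathcal E))\le H(Q|P)+\log2$, valid for any event $\mathcal E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:variance}]
Let $X^\pm$ solve \eqref{eq:feedback} from $x$ with the noises $\pm W$. Both have the law of $X$. Put $Z_t=\int_0^te^{(t-s)\mathsf A}dW_s$ and write
\[
\tfrac12(X^++X^-)=m,\qquad\tfrac12(X^+-X^-)=Z+U .
\]
By the parallelogram identity, $E|P^lX_\ell|^2\ge E|Z_\ell+P^lU_\ell|^2$. Moreover
\[
\dot U=\mathsf AU-\Bt(m,U)-\Bt(m,Z),\qquad U_0=0 .
\]
Let $I=\int_0^\ell(|X^+|_1^2+|X^-|_1^2)\,ds$ and $Z_*=\sup_{[0,\ell]}|Z|$. Integration by parts gives $Z_*\le C\sup_{[0,\ell]}|W|$. Thus $EZ_*^2\le C\ell$, and for a large constant $C_1$ the event $\mathcal G=\{L\ell I\le1,\ Z_*^2\le C_1L\ell\}$ satisfies
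\begin{equation}\label{eq:bad}
E[Z_*^2;\mathcal G^c]\le CL^2\ell^2\,EI+\nu^2\ell ,
\end{equation}
by Markov's inequality and the Gaussian tail of $Z_*$.

We first bound $U$ on $\mathcal G$. Split $m$ at frequency $1/\nu$. The velocity gradient of the low part is at most $C\sqrt L\,|m|_1$ in $L^\infty$, and that of the high part is at most $\nu|m|_1$ in $L^2$. With $\|\KK U\|_{L^4}^2\le C|U|_{-1}|U|$ and Young's inequality we obtain
\[
\tfrac d{dt}|U|_{-1}^2\le C\bigl(\sqrt L\,|m|_1+\nu|m|_1^2\bigr)|U|_{-1}^2+C|m||Z||U|_{-1}.
\]
On $\mathcal G$ the integral of the bracket over $[0,\ell]$ is at most $(L\ell I)^{1/2}+\nu I\le2$. Hence $\sup_{[0,\ell]}|U|_{-1}\le CZ_*(\ell I)^{1/2}$ on $\mathcal G$.

Next write $P^lU_\ell=U^{(1)}+U^{(2)}$, where
\[
U^{(1)}=-\int_0^\ell e^{(\ell-s)\mathsf A}P^l\Bt(e^{s\mathsf A}x,Z_s)\,ds,\qquad|U^{(1)}|\le C\ell|x|Z_* .
\]
The coordinates of $Z$ along the $q_j$ are independent and centered, and the $q_j$ are orthogonal eigenvectors of $\mathsf A$. Since $B(q_j,q_j)=0$, we have $\ip{\Bt(z,q_j)}{q_j}=0$ for every $z$. Together these facts give the cancellation
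\begin{equation}\label{eq:cancel}
E\ip{Z_\ell}{U^{(1)}}=0 .
\end{equation}
Let $k_*=\max_{k\in\ZZ}|k|$. The vector $P^l\Bt(z,Z_s)$ depends on $z$ only through $P_{2k_*}z$, and $|P_{2k_*}\Bt(z,z')|\le C|z|_{-1}|z'|_{-1}$ by \eqref{eq:forms}. The equation for $m$ contains no noise, so $|P_{2k_*}(m_s-e^{s\mathsf A}x)|\le CI$. Therefore, on $\mathcal G$,
\[
|U^{(2)}|\le C\ell IZ_*+C\int_0^\ell|m||U|_{-1}\,ds\le C\ell IZ_* .
\]
Using \eqref{eq:cancel}, then $\ell|x|1_{\mathcal G^c}\le\ell^2|x|^2+1_{\mathcal G^c}$ and \eqref{eq:bad}, we get
\begin{align*}
E|P^lX_\ell|^2&\ge E\bigl[|Z_\ell|^2+2\ip{Z_\ell}{U^{(1)}+U^{(2)}};\mathcal G\bigr]\\
&\ge E|Z_\ell|^2-C(1+\ell|x|)\,E[Z_*^2;\mathcal G^c]-CL\ell^2EI\\
&\ge E|Z_\ell|^2-C\bigl(L^2\ell^2EI+\ell^3|x|^2+\nu^2\ell\bigr).
\end{align*}
Finally $2\beta E|Z_\ell|^2\ge\sigma^2-C\nu/\beta-Ce^{-2\beta\ell}\ge\sigma^2-C\nu\ell$. Multiplying the last display by $2\beta=2L/\ell$ proves the lemma.
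\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $J_{t,\tau}$ be the solution operator, from time $t$ to time $\tau$, of the equation linearized along $X$. We need two lemmas, proved below.

\begin{lemma}\label{lem:short}
If $|x|\le2\nu^{-2}$ and $\|w\|\le3$, then $|e^{\sqrt{\nu t}\,|\nabla|}X_t|\le C\nu^{-2}$ for $t\le2\tau$. On this set of $(x,w)$, the operators $J_{t,\tau}$ and the first two derivatives of $\Phi$ are bounded by $C$.
\end{lemma}

\begin{lemma}\label{lem:obs}
With probability at least $1-2\tau^3$ we have $\|W\|\le1$ and, for all $\phi\in\HH$,
\[
|P_N\phi|\le\tau^{-CN^2}\sup_{t\in[\tau/2,\tau]}|P^lJ_{t,\tau}^*\phi|+\tau|\phi| .
\]
\end{lemma}

We use the shift coupling and first choose $M$ and $b$. Recall that $Av=\int_0^\tau J_{t,\tau}\dot v_t\,dt$. So the average of $P^lJ^*_{t,\tau}\phi$ over any of the $M$ subintervals has norm at most $C(M/\tau)^{1/2}|A^*\phi|$. By the adjoint equation and Lemma \ref{lem:short}, this function of $t$ has Lipschitz constant at most $\tau^{-C}|\phi|$ on $[\tau/2,\tau]$. Take $M$ even and of size $\tau^{-CN^2}$ with $C$ large. On the event of Lemma \ref{lem:obs} we then have, for a constant $C_2$,
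\begin{equation}\label{eq:obsA}
|P_N\phi|\le\tau^{-C_2N^2}|A^*\phi|+2\tau|\phi|\qquad\text{for all }\phi\in\HH .
\end{equation}
Put $b=\tau^{C_2N^2+1}$.

By Lemma \ref{lem:short}, the shift \eqref{eq:shift} is bounded by $\kappa=Cb^{-4}r$ and is $\kappa$-Lipschitz along $\mathcal H_M$. If $C_*$ is large, then $dM\kappa\le1/2$. The noise is the sum of a standard Gaussian vector $z\in\mathcal H_M$ and independent Brownian bridges. Given the bridges, $z\mapsto z+v$ is a bi-Lipschitz bijection of a space of dimension $dM$. By the change of variables formula,
\[
P[W'\ne\Psi(W)]\le E\bigl|\det(\mathrm{Id}+D_zv)\,e^{-z\cdot v-|v|^2/2}-1\bigr|\le CM\kappa\le\tau^3r/\delta_N,
\]
again for $C_*$ large.

Suppose now that $W'=\Psi(W)$. If $\|W\|\ge2$, then $W'=W$. Otherwise put $\phi=b^2(AA^*+b^2)^{-1}J(y-x)$, so that $|\phi|\le Cr$ and $|A^*\phi|\le Cbr$. Taylor's formula gives
\[
Y_\tau-X_\tau=(1-\chi)J(y-x)+\chi\phi+O(r^2+\kappa^2),\qquad\chi=\chi(\|W\|).
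\]
For $C_*$ large the error is at most $\tau r$, and so $|Y_\tau-X_\tau|\le Cr$. This proves (b). On the event of Lemma \ref{lem:obs} we have $\chi=1$, and \eqref{eq:obsA} gives $|P_N\phi|\le C\tau r$. Since $|\phi|_{-1}\le|P_N\phi|+|\phi|/N$ and $\tau\le1/N$, (a) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:short}]
We have $|B(x,y)|_{-3/2}\le C\|y\,\KK x\|_{L^{4/3}}\le C|x||y|$. The same bound holds when all Fourier coefficients and multipliers are replaced by their moduli. It therefore holds with a weight $e^{a|\nabla|}$, $a\ge0$, in all three norms. The operator $e^{(\sqrt{\nu t}-\sqrt{\nu s})|\nabla|}e^{\nu(t-s)\Delta}$ maps $H^{-3/2}$ to $\HH$ with norm at most $C(\nu(t-s))^{-3/4}$.

In the norm $\sup_{t\le2\tau}|e^{\sqrt{\nu t}|\nabla|}X_t|$, the mild equation thus takes the form $X=\mathcal L(x,w)-\mathcal B(X,X)$. Here $\mathcal L$ is affine and bounded by $C(1+|x|+\|w\|)$, and $\mathcal B$ is bilinear with norm at most $C\nu^{-3/4}\tau^{1/4}\le C\nu^4$. The contraction principle and the implicit function theorem give the bounds on $X$ and $\Phi$. The same estimate without weights bounds $J_{t,\tau}$.
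\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:obs}]
A \emph{letter} is a multi-index $a\in\mathbb N_0^d$ with $|a|\le2$, and $w^a$ is the corresponding monomial in the coordinates of $w$. For a word $\alpha=(a_1,\dots,a_k)$ of length $|\alpha|=k$, define
\[
S_\emptyset=1,\qquad S_\alpha(s)=\int_0^sw_u^{a_1}\,S_{(a_2,\dots,a_k)}(u)\,du .
\]

\begin{lemma}\label{lem:iterated}
Let $w$ be a standard Brownian motion in $\mathbb R^d$, let $n\ge1$ and $0<\gamma\le1/(2n)$. With probability at least $1-\gamma$, all real families $(c_\alpha)$ satisfy
\[
\sup_{s\le1}\Bigl|\sum_{|\alpha|\le n}c_\alpha S_\alpha(s)\Bigr|\ge\gamma^{Cn^2}\max_{|\alpha|\le n}|c_\alpha| .
\]
\end{lemma}

\begin{lemma}\label{lem:lattice}
For $0<|k|\le N$, the function $e^{ik\cdot\xi}$ is a complex linear combination of vectors $\Bt(\cdots\Bt(q_{j_0},q_{j_1})\cdots,q_{j_i})$ with $0\le i\le CN$. The moduli of the coefficients sum to at most $C^N$.
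\end{lemma}

We expand backwards from time $\tau$. The process $w_s=W_{\tau-s}-W_\tau$ is a Brownian motion. Put
\[
U_s=X_{\tau-s}-w_s,\qquad\psi_s=J^*_{\tau-s,\tau}\phi,\qquad F(x)=\nu\Delta x-B(x,x)+f,
\]
and write $F(U+w)=\sum_aw^aF_a(U)$. Then $\dot U=-\sum_aw^aF_a(U)$ and $\dot\psi=\sum_aw^aDF_a(U)^*\psi$. For a polynomial vector field $R$, this gives the pathwise identity
\[
\tfrac d{ds}\ip{\psi_s}{R(U_s)}=\sum_aw_s^a\,\ip{\psi_s}{(\mathfrak D_aR)(U_s)},\qquad\mathfrak D_aR=DF_a\,R-DR\,F_a .
\]
Fix $q\in\{q_1,\dots,q_d\}$ and let $R_\alpha=\mathfrak D_{a_k}\cdots\mathfrak D_{a_1}q$. If $a$ is the $j$th unit vector and $R$ is constant, then $\mathfrak D_aR=-\Bt(R,q_j)$. So the vectors of Lemma \ref{lem:lattice} are, up to sign, of the form $R_\alpha$ with all letters of degree one. Choose $n\in[N,CN]$ such that all these words have length at most $n/2$.

Assume $\|W\|\le1/2$, which fails with probability less than $\tau^3$, and let $s\le\tau/2$. In the norms $\|x\|_{(r)}=\sum_ke^{r|k|}|\hat x_k|$, Lemma \ref{lem:short} gives $\|U_s\|_{(\tau)}\le\tau^{-C}$. By induction, $R_\alpha(U)$ with $|\alpha|=k$ is a sum of at most $C^kk!$ terms. Each term is built from $U$, $f$ and the $q_j$ by at most $k$ applications of $\nu\Delta$ or $B$. If we lower $r$ by $\tau/(k+1)$ at each application, each one costs a factor $C((k+1)/\tau)^2$. As $n\le C/\tau$, we obtain $|R_\alpha(U_s)|\le\tau^{-Cn}$ for $|\alpha|\le n+1$.

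Iterating the pathwise identity now gives, for $s\le\iota\le\tau/2$,
\[
\Bigl|\ip{\psi_s}q-\sum_{|\alpha|\le n}\ip\phi{R_\alpha(X_\tau)}S_\alpha(s)\Bigr|\le\iota^{n+1}\tau^{-Cn}|\phi| .
\]
Under Brownian scaling from $[0,1]$ to $[0,\iota]$, $S_\alpha$ is multiplied by $\iota^{|\alpha|+\sum_i|a_i|/2}$. For the words from Lemma \ref{lem:lattice} this factor is at least $\iota^{3n/4}$. Apply Lemma \ref{lem:iterated} with $\gamma=\tau^3$ to the rescaled path. The lemma holds for all coefficients at once, so it does not matter that ours depend on the noise. For these words we get
\[
|\ip\phi{R_\alpha}|\le\tau^{-Cn^2}\Bigl(\iota^{-3n/4}\sup_{s\le\iota}|P^l\psi_s|+\iota^{n/4}|\phi|\Bigr).
\]
Take $\iota=\tau^{C'n}$ with $C'$ large, use Lemma \ref{lem:lattice}, and sum over $|k|\le N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:iterated}]
Note that $(Cn)^{Cn}\le\gamma^{-C'n}$. First fix a deterministic family with $\max|c_\alpha|=1$ and put $F=\sum c_\alpha S_\alpha$.

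\emph{Step 1: one It\^o--Taylor coefficient is large.} Consider formal linear combinations of the symbols $w^bS_\alpha$, $b\in\mathbb N_0^d$, of weight $|b|+3|\alpha|\le3n$. Let $\partial_j$ differentiate the monomial $w^b$. Let $T_a$ delete the first letter of $\alpha$ if that letter is $a$, and give zero otherwise. Put
\[
\Lambda=\sum_aw^aT_a,\qquad D_0=\Lambda+\tfrac12\sum_j\partial_j^2,\qquad D_j=\partial_j\quad(1\le j\le d).
\]
It\^o's formula reads $dF=D_0F\,ds+\sum_jD_jF\,dw^j$, and each of these operators lowers the weight. Hence there is a finite expansion
\begin{equation}\label{eq:ito}
F(s+u)=\sum_{|\mathbf i|\le3n}D_{\mathbf i}F(s)\,I_{\mathbf i}(s,s+u).
\end{equation}
Here $\mathbf i$ runs over words in $\{0,\dots,d\}$, $D_{\mathbf i}$ is the corresponding product of operators, and $I_{\mathbf i}$ is the iterated It\^o integral with $dw^0=ds$.

Let $\Lambda_a=\sum_{a'}(\partial^aw^{a'}/a!)\,T_{a'}$. This operator equals $\Lambda$, $[\partial_j,\Lambda]$ or $[\partial_i,[\partial_j,\Lambda]]/a!$, so it is a fixed noncommutative polynomial in $D_0,\dots,D_d$. The value of $\Lambda_{a_k}\cdots\Lambda_{a_1}F$ at time $0$ is $c_{(a_1,\dots,a_k)}$. Therefore some word $\mathbf i_0$ has $|D_{\mathbf i_0}F(0)|\ge2\mu$, where $\mu=C^{-n}$.

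Let $m=\lceil\gamma^{-C_3n}\rceil$ with $C_3$ large, and let $\mathcal E=\{\sup_{s\le1/m}|w_s|\le m^{-1/4}\}$. Then $P[\mathcal E^c]\le\gamma/2$. The moduli of the coefficients of $D_{\mathbf i_0}F$ sum to at most $(Cn)^{Cn}$. On $\mathcal E$, each non-constant symbol is bounded by $m^{-1/4}$ on $[0,1/m]$. Thus $|D_{\mathbf i_0}F|\ge\mu$ on $[0,1/m]$ when $\mathcal E$ occurs.

\emph{Step 2: a second moment bound.} For deterministic numbers $z_{\mathbf i}$ we claim
\begin{equation}\label{eq:gram}
E\int_0^1\Bigl(\sum_{|\mathbf i|\le3n}z_{\mathbf i}I_{\mathbf i}(0,u)\Bigr)^2du\ge(Cn)^{-Cn}\max_{\mathbf i}z_{\mathbf i}^2 .
\end{equation}
By the It\^o isometry, the left side is the sum over $k\ge0$ and $j_1,\dots,j_k\ge1$ of
\[
\int_{t_i\ge0,\ t_0+\dots+t_k\le1}\Bigl(\sum_{n_0,\dots,n_k}z_{0^{n_0}j_10^{n_1}\cdots j_k0^{n_k}}\prod_{i=0}^k\frac{t_i^{n_i}}{n_i!}\Bigr)^2dt .
\]
Restrict the integral to the cube $[0,1/(k+1)]^{k+1}$ and rescale to the unit cube. The rescaling and the factorials cost at most $(Cn)^{Cn}$. Then expand in products of orthonormal Legendre polynomials of total degree at most $3n$. There are at most $C^n$ such products, each with coefficients at most $C^n$. So each coefficient of the polynomial is at most $C^n$ times its $L^2$ norm, which proves \eqref{eq:gram}.

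\emph{Step 3: many trials and a net.} For $0\le i<m$ put $s_i=i/m^2$ and $\Theta_i=\int_0^1F(s_i+u/m^2)^2du$. Condition on the past up to $s_i$, and suppose $|D_{\mathbf i_0}F(s_i)|\ge\mu$. By \eqref{eq:ito}, \eqref{eq:gram} and scaling, $E\Theta_i\ge2\lambda^2$, where $\lambda=(Cn)^{-Cn}m^{-6n}$. Hypercontractivity for Wiener chaos of order at most $3n$, together with Minkowski's inequality, gives $E\Theta_i^2\le C^n(E\Theta_i)^2$. By the Paley--Zygmund inequality, $\Theta_i\ge\lambda^2$ with conditional probability at least $C^{-n}$. Hence
\[
P\Bigl[\mathcal E,\ \sup_{[0,1/m]}|F|<\lambda\Bigr]\le(1-C^{-n})^m .
\]
There are at most $C^n$ words $\alpha$, and on $\mathcal E$ we have $|S_\alpha|\le1$ on $[0,1/m]$. The sphere $\max|c_\alpha|=1$ has a $\lambda/2$-net in the $\ell^1$ norm with at most $\exp(C^n\log m)$ points. The constants $C$ do not depend on $C_3$. For $C_3$ large, a union bound therefore shows that with probability at least $1-\gamma$ every point of the sphere has $\sup|F|\ge\lambda/2\ge\gamma^{C'n^2}$.
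\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
Write $e_k=e^{ik\cdot\xi}$. Then
\[
\Bt(e_l,e_j)=\pm(l^\perp\cdot j)\bigl(|l|^{-2}-|j|^{-2}\bigr)e_{l+j}.
\]
Call the move $l\to l+j$, with $j\in\ZZ$, admissible if this coefficient is nonzero. Since $\ZZ$ is finite, its modulus is then at least $1/C$. Under Assumption \ref{ass:Z}, every $k\ne0$ can be reached from $\ZZ$ by admissible moves \cite[Section 4]{HM06}. It suffices to show that $C|k|$ moves are enough. Any fixed finite set of $k$ is covered by the cited result, so it suffices to reach each large $k$ in at most two moves from a point of norm at most $|k|-1/C$.

Choose $j\in\ZZ$ with $k\cdot j\ge|k|/C$. If $k$ is not parallel to $j$, use $k-j\to k$. Otherwise choose $j'\in\ZZ$ not parallel to $j$ with $k\cdot j'\ge0$, and use $k-j'-j\to k-j'\to k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_0$ be the constant of Lemma \ref{lem:quiet} below and let $C_4$ be a large constant. Put
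\begin{equation}\label{eq:delta}
\tau=\frac h{2\lceil\nu^{-C_0-20}\rceil},\qquad N_*=\bigl\lceil C_4(\nu\tau)^{-1/2}\bigr\rceil,\qquad\delta=\delta_{N_*}.
\end{equation}
Write $\eta=\eta_0\nu$ and $\Xi_t=\exp\bigl(\frac12\eta\nu\int_0^t|X_s|_1^2ds\bigr)$.

\begin{lemma}\label{lem:lyap}
For $\eta_0$ small there is $K=\exp(C/\nu)$ such that for $t\ge0$,
\[
E_xV(X_t)\le e^{-t}V(x)+K\min\{1,t\}.
\]
For $t\le1$ we also have
\[
E_xV(X_t)^2\le e^{Ct}V(x)^2,\quad E_x\Xi_t^2\le CV(x),\quad E_x[\Xi_tV(X_t)]\le e^{-t}V(x)+CKV(x)^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{lem:global}
There are a multiple $T\in[L/\nu,CL^2/\nu]$ of $2\tau$ and $p=\exp(-C\,\Rey\,L^4)$ such that for all $|x|,|y|\le\nu^{-2}$ some coupling satisfies $P[\,g(|X_T-Y_T|)\le1/2\,]\ge p$.
\end{lemma}

We set
\begin{equation}\label{eq:rate}
\epsilon=p/(40K),\qquad c=\epsilon/T .
\end{equation}
Fix $x\ne y$ and write
\[
r=|x-y|,\quad S=V(x)+V(y),\quad G=1+\epsilon S,\quad \omega_t=\WW_\dd(\delta_xp_t,\delta_yp_t).
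\]
We use the following standard fact, see \cite[Theorem 4.8]{Villani}: if $\omega_t\le a\,\dd(x,y)$ for all $x,y$, then $\WW_\dd(\mu p_t,\mu'p_t)\le a\,\WW_\dd(\mu,\mu')$ for all $\mu,\mu'$. Such bounds can therefore be iterated. We first consider times $t\le2\tau$.

\emph{Case 1: $r>\delta$.} Then $\dd(x,y)=G$, and Lemma \ref{lem:lyap} gives $\omega_t\le(1+2\epsilon Kt)\,\dd(x,y)$.

\emph{Case 2: $r\le\delta$ and $|x|>\nu^{-2}$.} Use synchronous coupling. By \eqref{eq:growth} and the choice of $\theta$, we have $g(|X_t-Y_t|)\le g(r)\,\Xi_t$, where $\Xi_t$ may be formed with either solution. Lemma \ref{lem:lyap} gives
\[
\omega_t\le g(r)\bigl(e^{-t}\epsilon S+CS^{1/2}\bigr)\le(e^{-t}+\tau^2)\,\dd(x,y),
\]
because $S\ge\exp(\eta_0\nu^{-3})$ is much larger than $(\epsilon\tau^2)^{-2}$.

\emph{Case 3: $r\le\delta$ and $|x|\le\nu^{-2}$.} Let $\Gamma=C_*\exp(C\nu^{-1}\int_0^{2\tau}|X_s|_1^2ds)$, with $C$ from \eqref{eq:growth}. By Jensen's inequality and Lemma \ref{lem:lyap},
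\[
E\,\Gamma^{4\theta}\le C_*^{4\theta}\,(CV(x))^{C\theta\nu^{-3}}\le2 .
\]
Also, the $L^2$ norm of $1+\epsilon V(X_t)+\epsilon V(Y_t)$ is at most $e^{Ct}G$ for any coupling. Synchronous coupling therefore gives $\omega_t\le\frac32\dd(x,y)$.

For $t=2\tau$ we do better. Use Theorem \ref{thm:local} with $N=N_*$ on $[0,\tau]$, and synchronous coupling on $[\tau,2\tau]$. Let $r'=|X_{2\tau}-Y_{2\tau}|$. If $C_4$ is large, then (a), Lemma \ref{lem:short} and \eqref{eq:smooth} give $r'\le r/2$ with probability at least $1-2\tau^2$. By (b) and \eqref{eq:growth}, $r'\le\Gamma r$ outside an event of probability at most $\tau^2r/\delta\le\tau^2g(r)^2$. Hence, by the Cauchy--Schwarz inequality,
\[
E\,g(r')^2\le g(r)^2\bigl(4^{-\theta}+2\tau+\tau^2\bigr),\qquad
\omega_{2\tau}\le(1-\theta+3\tau)^{1/2}e^{C\tau}\,\dd(x,y).
\]

Since $\tau\ll\theta$, Cases 2 and 3 give $\omega_{2\tau}\le(1-\tau)\,\dd(x,y)$ whenever $r\le\delta$. For all $x,y$ we have $\omega_{2\tau}\le(1+4\epsilon K\tau)\,\dd(x,y)$, and $\omega_t\le\frac32\dd(x,y)$ for $t\le2\tau$. Note that $\epsilon KT=pT/40\ll\tau$.

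We claim that $\omega_T\le(1-\epsilon)\,\dd(x,y)$ for all $x,y$. If $r\le\delta$, this follows from $\omega_T\le(1-\tau)e^{2\epsilon KT}\dd(x,y)$. If $r>\delta$ and $S\ge8K$, then
\[
\omega_T\le1+\epsilon(e^{-T}S+2K)\le1+\epsilon S/2\le(1-\epsilon)G .
\]
If $r>\delta$ and $S<8K$, then $|x|,|y|\le C/\nu$, and Lemma \ref{lem:global} gives
\[
\omega_T\le1+10\epsilon K-p/2=1-p/4\le(1-\epsilon)G .
\]
This proves the claim. For general $t\ge0$, iteration yields the factor $\frac32e^{2\epsilon KT}(1-\epsilon)^{\lfloor t/T\rfloor}\le2e^{-ct}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lyap}]
For $0<\lambda\le2\eta$, It\^o's formula shows that the drift of $e^{\lambda|X|^2}$ is at most
\[
\lambda e^{\lambda|X|^2}\bigl(-2\nu|X|_1^2+2\ip fX+\sigma^2+2\lambda\sigma^2|X|^2\bigr)\le e^{\lambda|X|^2}\bigl(C-\lambda\nu|X|_1^2\bigr),
\]
provided $\eta_0$ is small. So $e^{-Ct}V(X_t)^2$ and $e^{-Ct}\Xi_t^2V(X_t)$ are supermartingales. Moreover $(C-\frac12\eta\nu|x|^2)V(x)\le K-V(x)$ for all $x$, with $K=\exp(C/\nu)$. The drift of $V(X_t)$ is thus at most $K-V(X_t)$, and that of $\Xi_tV(X_t)$ is at most $\Xi_t(K-V(X_t))$. The claims follow by localization and from $E_x\Xi_t\le CV(x)^{1/2}$.
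\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:global}]
For a path $w$ in $\HH^l$ with $w_0=0$, define
\[
\zeta_1(t)=\int_0^tw\,ds,\qquad\zeta_2(t)=\int_0^tB(w,w)\,ds,\qquad\zeta_3(t)=\int_0^t\Bt(w,\zeta_2)\,ds .
\]
These take values in a fixed finite-dimensional space of trigonometric polynomials. Paths are concatenated by adding their increments.

\begin{lemma}\label{lem:quiet}
There is a set $\mathcal Q$ of paths on $[0,h]$ with $P[(W_t+tf)_{t\le h}\in\mathcal Q]\ge h^{C_0}$, such that every concatenation $w$ of at most $h^{-4}$ paths from $\mathcal Q$ satisfies, at all times,
\begin{equation}\label{eq:quiet}
|w|\le Ch^{1/2},\quad|\zeta_1|\le Ch^{3/2},\quad|\zeta_2|\le Ch^2,\quad|\zeta_3|\le Ch^{7/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:laminar}
Suppose that $w_t=W_t+tf$ satisfies \eqref{eq:quiet} on $[0,T_2]$ and that $|X_0|^2\le h$. Then $|X_t-w_t|\le Ch^2$ on $[t_0,T_2]$, where $t_0=CL/\nu$. If moreover $\rho$ solves \eqref{eq:diff} on $[u,t]\subset[t_0,T_2]$ and $|\rho_u|^2\le h$, then
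\begin{equation}\label{eq:lam}
|\rho_t|\le2e^{-\nu(t-u)/4}|\rho_u|,\qquad|\rho_t|\le C(\nu(t-u))^{-1/2}|\rho_u|_{-1}.
\end{equation}
\end{lemma}

Choose $T_1\in[4L/\nu,5L/\nu]$ to be a multiple of $h$, and run the two solutions independently up to time $T_1$. By Proposition \ref{prop:quench}, both end in $\{|x|^2\le h\}$ with probability at least $\exp(-C\,\Rey\,L^4)$. We condition on this event and restart the clock. Put
\[
k_0=\lceil C_*\log_2(1/\tau)\rceil,\qquad k_1=k_0N_*^2+\lceil1/\theta\rceil+1,\qquad N_k=\bigl\lfloor(k/k_0)^{1/2}\bigr\rfloor .
\]
Then $k_0\le CL$ and $k_1\le4k_0N_*^2$. For $k_0\le k\le k_1$ we have $1\le N_k\le1/\tau$ and $2^{-k}\le\delta_{N_k}$.

We follow a deterministic schedule, in which $C_5$ is a large constant and all durations are rounded up to multiples of $\tau$.
\begin{enumerate}
\item Couple synchronously for a time $C_5L/\nu$.
\item For $k=k_0,\dots,k_1-1$, apply Theorem \ref{thm:local} with $N=N_k$ for a time $\tau$, and then couple synchronously for a time $C_5/(\nu N_k^2)$. If the hypotheses of the theorem do not hold, use synchronous coupling instead.
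\item Couple synchronously up to the next multiple $T_2$ of $h$.
\end{enumerate}
In each step both noises are Brownian conditionally on the joint past, so this defines a coupling. Its duration is
\[
T_2\le\frac{CL}\nu+\sum_{k=k_0}^{k_1}\Bigl(\frac{Ck_0}{\nu k}+2\tau\Bigr)\le\frac{CL^2}\nu ,
\]
since $\log k_1\le CL$ and $\tau k_1\le CL/\nu$.

Say that a shift step \emph{fails} if the hypotheses of Theorem \ref{thm:local} hold but the event in (a) does not. Divide $[0,T_2]$ into windows of length $h$. Their number is at most $C\,\Rey\,L^3\le h^{-4}$. Call a window good if the increment path of $W_t+tf$ on it lies in $\mathcal Q$ and no step in it fails. Given the past, a window is good with probability at least $h^{C_0}-(h/\tau)\tau^2\ge h^{C_0}/2$. So all windows are good with probability at least $\exp(-C\,\Rey\,L^4)$.

Suppose this happens, and let $\rho=Y-X$. In the first phase Lemma \ref{lem:laminar} applies to both solutions, so $|\rho_{t_0}|\le Ch^2$. By \eqref{eq:lam}, $|\rho|\le2^{-k_0}$ at the end of that phase. Assume $|\rho|\le2^{-k}$ at the start of round $k$. Since $|X|\le C\sqrt h$, Theorem \ref{thm:local} applies. It gives $|\rho|\le C_*2^{-k}\le\sqrt h$ and $|\rho|_{-1}\le C_*2^{-k}/N_k$. By the second bound in \eqref{eq:lam}, $|\rho|\le2^{-k-1}$ at the end of the round. By induction, $|\rho_{T_2}|\le2^{1-k_1}\le2^{-1/\theta}\delta$. This is the claim with $T=T_1+T_2$.
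\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:quiet}]
When two bounded paths on bounded intervals are concatenated, the terminal values of $\zeta_1$ and $\zeta_2$ add up to an error $O(|w|)$. Those of $\zeta_3$ add up to an error $O(|w|+|\zeta_2|)$. In both errors the quantities are evaluated at the end of the first path. Since $B(q_j,q_j)=0$, we have
\[
\zeta_2=\sum_{i<j}\Bt(q_i,q_j)\int w^iw^j\,ds .
\]

Let $\gamma=h^{20}$. The set of paths on $[0,1]$ with $\|w\|\le1$ and $|w_1|\le\gamma$ has Wiener measure at least $\gamma^C$. By the pigeonhole principle it has a subset $\mathcal A$ of measure at least $\gamma^C$ on which all the integrals $\int_0^1w^i$ and $\int_0^1w^iw^j$ are constant up to $\gamma$. Consider the $2^d$ images of $\mathcal A$ under changes of sign of the coordinates, and concatenate one path from each image. The resulting set of paths has measure at least $\gamma^C$. Its elements have terminal values $w,\zeta_1,\zeta_2=O(\gamma)$, because the signs cancel.

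By the pigeonhole principle again, this set has a subset $\mathcal A'$ of measure at least $\gamma^C$ on which the terminal value of $\zeta_3$ is constant up to $\gamma$. Concatenate a path from $\mathcal A'$ with a path from $-\mathcal A'$. As $\zeta_3$ is odd in $w$, all four terminal values are now $O(\gamma)$.

Let $\mathcal Q$ be the Brownian rescaling of this last set to $[0,h]$. Its elements satisfy \eqref{eq:quiet}, with terminal values $O(\gamma)$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[
P[(W_t+tf)\in\mathcal Q]\ge P[W\in\mathcal Q]^2/C\ge h^{C_0}.
\]
In a concatenation of $n\le h^{-4}$ such paths, the values at the junctions are $O(n\gamma)$ for $w$, $O(n^2\gamma)$ for $\zeta_1$ and $\zeta_2$, and $O(n^3\gamma)$ for $\zeta_3$. All are $O(h^8)$, so \eqref{eq:quiet} holds throughout.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:laminar}]
We first study the equation
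\begin{equation}\label{eq:model}
\dot\rho=\nu\Delta\rho-\Bt(w+U,\rho)-B(\rho,\rho)+R,\qquad|U|\le Ch^2,
\end{equation}
as long as $|\rho|\le4\sqrt h$. For $s\in\{-1,0\}$ and $z\in\HH^l$ put
\[
\Sigma_s(z;\rho,\rho')=\ip{\Bt(z,\rho)}{\rho'}_s+\ip{\Bt(z,\rho')}\rho_s .
\]
The transport terms cancel in this sum. With $v=\KK\rho$ and $v'=\KK\rho'$, what remains is
\begin{align*}
\Sigma_0&=\int(v\cdot\nabla z)\rho'+(v'\cdot\nabla z)\rho,\\
\Sigma_{-1}&=\int(v\cdot\nabla\KK z)\cdot v'+(v'\cdot\nabla\KK z)\cdot v .
\end{align*}
Hence $|\Sigma_s(z;\rho,\rho')|\le C|z||\rho|_{s+i}|\rho'|_{s-i}$ for $i=0,1$. By \eqref{eq:quiet}, the modified energy
\[
H_s=|\rho|_s^2+\Sigma_s(\zeta_1;\rho,\rho)
\]
lies between $\frac12|\rho|_s^2$ and $2|\rho|_s^2$. In its derivative the terms $\pm\Sigma_s(w;\rho,\rho)$ cancel, leaving
\[
\dot H_s=-2\nu|\rho|_{s+1}^2-2\ip{\Bt(U,\rho)}\rho_s+2\ip R\rho_s+2\Sigma_s(\zeta_1;\rho,\dot\rho).
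\]
By \eqref{eq:B}, $|\dot\rho-R|_{s-1}\le C\sqrt h\,|\rho|_{s+1}$. Since $h^2=\nu/L^2$, we conclude that
\begin{equation}\label{eq:energy}
\dot H_s\le-(2\nu-Ch^2)|\rho|_{s+1}^2+C|R||\rho|\le-\nu|\rho|_{s+1}^2+C|R||\rho| .
\end{equation}

Now put $U=\nu\Delta\zeta_1-\zeta_2+\zeta_3$. Then $|U|\le Ch^2$ and $|U+\zeta_2|\le C\nu h^{3/2}$. A direct computation shows that $\rho=X-w-U$ solves \eqref{eq:model} with
\[
R=\nu\Delta U-\Bt(w,U+\zeta_2)-B(U,U),\qquad|R|\le C\nu h^2 .
\]
By \eqref{eq:energy} with $s=0$, we get $|\rho_t|\le2e^{-\nu t/4}\sqrt h+Ch^2$. In particular $|\rho|$ never reaches $4\sqrt h$, and $|X_t-w_t|\le Ch^2$ for $t\ge t_0$.

After time $t_0$, equation \eqref{eq:diff} is of the form \eqref{eq:model} with $U=X-w$ and $R=0$. So \eqref{eq:energy} with $s=0$ gives the first bound in \eqref{eq:lam}, on $[u,t]$ and on each of its subintervals. With $s=-1$ it gives $\nu\int_u^t|\rho|^2\le2|\rho_u|_{-1}^2$. Together these yield the second bound.
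\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:W1}]
If $|x-y|\le\delta$, then $|x-y|\le g(|x-y|)$. Otherwise $g(|x-y|)=1$ and $|x-y|\le\eta^{-1/2}(V(x)+V(y))$. In both cases $|x-y|\le\eta^{-1/2}\epsilon^{-1}\dd(x,y)$. Lemma \ref{lem:lyap} implies $\int V\,d\pi\le K$, so $\WW_\dd(\mu,\pi)\le2+\epsilon\int V\,d\mu$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:avg}]
Put $\bar\varphi=\varphi-\int\varphi\,d\pi$. Since $|\varphi(x)-\varphi(y)|\le2\,\dd(x,y)$, Theorem \ref{thm:main} gives $|p_u\bar\varphi(x)|\le4e^{-cu}(2+\epsilon V(x))$. By the Markov property and Lemma \ref{lem:lyap},
\[
|E_x[\bar\varphi(X_s)\bar\varphi(X_{s+u})]|\le8e^{-cu}(3+\epsilon V(x)).
\]
Integrating over $s$ and $u$ finishes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The mixing time with four forced modes}
The noise
\[
W_t=W^1_t\sin\xi_1+W^2_t\cos\xi_1+W^3_t\sin(\xi_1+\xi_2)+W^4_t\cos(\xi_1+\xi_2)
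\]
from \cite{HM06} satisfies Assumption \ref{ass:Z}. What follows applies to it and to every other admissible noise.

We first justify the name of the parameter $\Rey$. For $f=0$, the stationary balances of energy and enstrophy are
\[
2\nu\int|x|^2\,d\pi=\sum_j|q_j|_{-1}^2,\qquad2\nu\int|x|_1^2\,d\pi=\sigma^2,
\]
see \cite{KS}. Since $|x|_{-1}^2\le|x|^2\le|x|_{-1}|x|_1$, the mean square velocity $\int|x|_{-1}^2\,d\pi$ is of exact order $1/\nu$. The root mean square velocity divided by the viscosity is therefore of order $\nu^{-3/2}$.

Let $t_{\rm mix}(\kappa)$ be the first time after which $\WW^1(\delta_xp_t,\pi)\le\kappa$ for all $|x|\le1/\nu$. For such $x$ we have $V(x)\le e^{\eta_0/\nu}$. Corollary \ref{cor:W1} thus gives, for every $f\in\HH^l$ and $0<\kappa<1$,
\[
t_{\rm mix}(\kappa)\ \le\ \exp\bigl(C\,\Rey\,(\log\Rey)^4\bigr)\,\bigl(1+\log(1/\kappa)\bigr).
\]
By Corollary \ref{cor:avg}, one trajectory of length $\kappa^{-2}\exp(C\,\Rey\,(\log\Rey)^4)$, started at such an $x$, estimates the stationary mean of any $1$-Lipschitz observable bounded by $1$ with root mean square error at most $\kappa$.

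\subsection{Laminar states}
Since $\int V\,d\pi\le K$, the ball $\{|x|\le\nu^{-2}\}$ has $\pi$-measure at least $1/2$. Proposition \ref{prop:quench} and the invariance of $\pi$ give
\[
\pi\bigl(|x|\le\nu^{1/4}\bigr)\ \ge\ \exp\bigl(-C\,\Rey\,(\log\Rey)^4\bigr),
\]
although for $f=0$ the root mean square of $|x|$ is of order $\nu^{-1/2}$.

Our coupling passes through these rare laminar states, and that is why the bound on the mixing time is exponential. We do not prove a matching lower bound. Whether the mixing time for the four-mode noise above is polynomial in the Reynolds number remains open.

\begin{thebibliography}{99}
\bibitem{BL} J. Bedrossian and K. Liss. Quantitative spectral gaps for hypoelliptic stochastic differential equations with small noise. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem{BKL} J. Bricmont, A. Kupiainen and R. Lefevere. Exponential mixing of the 2D stochastic Navier--Stokes dynamics. \emph{Comm. Math. Phys.} 230, 2002.
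\bibitem{BKS} O. Butkovsky, A. Kulik and M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30, 2020.
\bibitem{EMS} W. E, J. C. Mattingly and Ya. Sinai. Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation. \emph{Comm. Math. Phys.} 224, 2001.
\bibitem{Eberle} A. Eberle. Reflection couplings and contraction rates for diffusions. \emph{Probab. Theory Related Fields} 166, 2016.
\bibitem{EGZ} A. Eberle, A. Guillin and R. Zimmer. Quantitative Harris-type theorems for diffusions and McKean--Vlasov processes. \emph{Trans. Amer. Math. Soc.} 371, 2019.
\bibitem{HM06} M. Hairer and J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.
\bibitem{HM08} M. Hairer and J. C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations. \emph{Ann. Probab.} 36, 2008.
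\bibitem{HM11} M. Hairer and J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.} 16, 2011.
\bibitem{HMS} M. Hairer, J. C. Mattingly and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149, 2011.
\bibitem{KNS} S. Kuksin, V. Nersesyan and A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. \emph{Geom. Funct. Anal.} 30, 2020.
\bibitem{KS} S. Kuksin and A. Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.
\bibitem{KuSt} S. Kusuoka and D. Stroock. Applications of the Malliavin calculus, II. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 32, 1985.
\bibitem{LR} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20, 1995.
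\bibitem{LLL} Q. Lin, R. Liu and K. Lu. Spectral gap for the stochastic primitive equations under degenerate Brownian forcing. arXiv:2610.05814, 2026.
\bibitem{LXZ} Z. Liu, S. Xiang and Z. Zhang. Exponential mixing for the stochastic Navier--Stokes equation with localized noise. arXiv:2608.28964, 2026.
\bibitem{MP} J. C. Mattingly and \'E. Pardoux. Malliavin calculus for the stochastic 2D Navier--Stokes equation. \emph{Comm. Pure Appl. Math.} 59, 2006.
\bibitem{Shirikyan} A. Shirikyan. Control and mixing for 2D Navier--Stokes equations with space-time localised noise. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.
\bibitem{Sussmann} H. J. Sussmann. A general theorem on local controllability. \emph{SIAM J. Control Optim.} 25, 1987.
\bibitem{Villani} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\bibitem{Zimmer} R. Zimmer. Explicit contraction rates for a class of degenerate and infinite-dimensional diffusions. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5, 2017.
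\end{thebibliography}

\end{document}
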